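\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\bS}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fo}{\mathfrak o}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\even}{\mathrm{even}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}

\title{Minimal Hamiltonian manifolds and\\ the symplectic Petrie conjecture}
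\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A {\bf minimal Hamiltonian manifold} is a closed connected symplectic $2n$-manifold that carries a non-trivial Hamiltonian circle action and has the even Betti numbers of $\C P^n$. We show that its quantum cohomology is semisimple and that its odd Betti numbers vanish. If its integral cohomology ring is that of $\C P^n$, we show that its Chern classes and weights are those of a linear action. This proves the symplectic Petrie conjecture in every dimension, with no hypothesis on the fixed set.
\end{abstract}

\tableofcontents

\section{Introduction}

Suppose that the circle $T=S^1$ acts non-trivially, in a Hamiltonian fashion, on a closed connected symplectic manifold $(M,\omega)$ of dimension $2n$. The powers of $[\omega]$ show that $b_{2i}(M)\geq1$ for $0\leq i\leq n$. This paper is about the case of equality.

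\begin{Definition}
Such an $M$ is a {\bf minimal Hamiltonian manifold} if $b_{2i}(M)=1$ for $0\leq i\leq n$. For a prime $p$, it is {\bf $p$-minimal} if $H^*(M;\Fp)\cong H^*(\C P^n;\Fp)$ as graded rings.
\end{Definition}

Petrie \cite{Pe} conjectured that a homotopy $\C P^n$ with a non-trivial smooth circle action has the Pontryagin classes of $\C P^n$. Tolman \cite[Question~1]{To} asked whether a minimal Hamiltonian manifold has the cohomology groups of $\C P^n$, and whether its integral cohomology ring determines its Chern classes. By the {\bf symplectic Petrie conjecture} we mean the second statement for the ring of $\C P^n$. For isolated fixed points this is Conjecture~1 of \cite{Li}.

Our main result, Theorem~\ref{T.petrie}, proves this conjecture. If $H^*(M;\Z)=\Z[x]/(x^{n+1})$, with $x$ a positive multiple of $[\omega]$, then
$$
c(M)=(1+x)^{n+1}\qquad\text{and}\qquad p(M)=(1+x^2)^{n+1},
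$$
and the weights and equivariant Chern classes are those of a linear action on $\C P^n$.

The proof is arithmetic. The even quantum cohomology of $M$ has a single relation $f(x,q)$, and the action deforms it to a relation $F(x,u,q)$. In Section~\ref{S.prelim} we use the shift operator to produce a vector field tangent to $F=0$. In Section~\ref{S.coh} we deduce that $f$ is square-free for every minimal Hamiltonian manifold. It follows that the odd Betti numbers vanish, which answers Tolman's first question over $\Q$, and that the index of $M$ divides $n$ or $n+1$ (Theorem~\ref{T.zero}). Section~\ref{S.iso} compares the quantum cohomology of $M$ modulo $p$ with that of a component of $M^{\Z/p}$. This allows us to prove by induction, in Section~\ref{S.p}, that $f$ stays square-free modulo $p$ when $M$ is $p$-minimal (Theorem~\ref{T.p}). An integral cohomology projective space is $p$-minimal for every $p$. In Section~\ref{S.chern}, Minkowski's theorem that $\Q$ has no unramified extension then gives $c_1(M)=(n+1)x$, and an argument of Hattori leads to the remaining classes. We do not address Petrie's conjecture for arbitrary smooth actions.

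Earlier work restricts the dimension, the fixed set or the first Chern class. Tolman \cite{To} answered both questions in dimension six. Godinho--Sabatini \cite{GS} and Jang--Tolman \cite{JT} treated dimension eight with isolated fixed points. Li and Tolman \cite{LT} treated actions with two fixed components; these are the simple Hamiltonian manifolds of Hausmann and Holm \cite{HH}, which were our starting point. Hattori \cite{Ha1,Ha2} obtained standard Pontryagin classes, and standard weights at isolated fixed points, under the hypothesis $c_1(M)=(n+1)x$. Among our tools, Lemma~\ref{L.sigma}(i) is an integral form of the Lagrangian property of equivariant quantum cohomology \cite{Tel,GMP}, and Lemma~\ref{L.sigma}(ii) is modelled on the fixed point formula for shift operators in \cite{Ir}. Section~\ref{S.iso} is in the spirit of the localization theorems for Lagrangian Floer homology \cite{SS,BLM}, but does not use them.

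We end with three known quantum relations that illustrate Theorem~\ref{T.p}.

\begin{Example}
For $\C P^n$ we have $f=x^{n+1}-q$, which is square-free modulo every prime.
\end{Example}

\begin{Example}
For odd $n\geq3$, the Grassmannian $\tilde G_2(\mathbb R^{n+2})$ has $f=x(x^n-4q)$. It is $p$-minimal exactly when $p\neq2$, and these are the primes at which $f$ is square-free.
\end{Example}

\begin{Example}
The Fano threefold $V_5$ has $f=x^4-11qx^2-q^2$ (see \cite{BM}). It is $p$-minimal exactly when $p\neq5$, and the discriminant of $y^2-11y-1$ is $5^3$.
\end{Example}

\section{Preliminaries}\label{S.prelim}

Let $M$ be a minimal Hamiltonian manifold. Rescale $\omega$ so that $x=[\omega]$ generates $H^2(M;\Z)$ modulo torsion. The {\bf index} of $M$ is the integer $k$ with $c_1(M)=kx$ modulo torsion. Lift the action to a line bundle $L$ with $c_1(L)=x$, and write $x$ also for $c_1^T(L)$. Let $u$ generate $H^2(BT;\Z)$. Denote the fixed components by $M_i$, their dimensions by $2n_i$, and the weight of $L$ over $M_i$ by $a_i$. Up to sign and an additive constant, $a_i$ is the value of the moment map on $M_i$. By changing the lift we may make any one $a_i$ zero.

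We use the coefficient ring $R=\Q$, or $R=\Z_{(p)}$ if $M$ is $p$-minimal. In both cases $H^\even(M;R)=R[x]/(x^{n+1})$.

\begin{Lemma}\label{L.basic}
\begin{enumerate}
\item[(i)] $k>0$.
\item[(ii)] The $a_i$ are distinct, and $H_T^\even(M;R)=R[x,u]\big/\prod_i(x-a_iu)^{n_i+1}$.
\item[(iii)] If $M$ is $p$-minimal, the components of $M^{\Z/p}$ correspond bijectively to the residue classes of the $a_i$ modulo $p$. The ring $H^*(N;\Fp)$ of each component $N$ is generated by $x|_N$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The sum of the weights at $M_i$ is $ka_i$ plus a constant. The normal weights are positive where $a_i$ is largest and negative where it is smallest. This gives (i). The powers $1,x,\dots,x^n$ are a basis of $H_T^\even(M;R)$ over $R[u]$. By the localization theorem, $\prod_iH^\even(M_i;\Q)[u^{\pm1}]$ is therefore generated by $x$. On the $i$-th factor $x-a_iu$ is nilpotent of order exactly $n_i+1$, and (ii) follows. The same argument with the localization theorem for $\Z/p$ gives (iii).
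\end{proof}

By (i), $M$ is monotone, so its quantum product $*$ is defined by integer counts \cite{MS}. Let $q^d$ record the spheres of degree $d$, that is, of area $d$. By (ii), the even equivariant quantum cohomology is
$$
R[x,u,q]/(F),\qquad F(x,u,0)=\prod_i(x-a_iu)^{n_i+1}.
$$
The polynomial $F$ is monic in $x$. It is homogeneous of degree $n+1$ when $x,u,q$ have degrees $1,1,k$. The {\bf quantum polynomial} of $M$ is $f(x,q)=F(x,0,q)$. It presents the ordinary even quantum cohomology, so it does not depend on the action.

On $\cH=H_T^\even(M;R)[\hbar,q^{\pm1}]$ consider the quantum connection $\nabla=\hbar q\partial_q+x*$.

\begin{Theorem}[{\cite{LJ}, \cite[Theorems 1.1 and 1.2]{GMP}}]\label{T.shift}
There is an invertible, homogeneous, $R[\hbar,q^{\pm1}]$-linear operator $\bS$ on $\cH$ such that $\bS u=(u+\hbar)\bS$ and $\bS\nabla=\nabla\bS$.
\end{Theorem}

This holds for every closed monotone Hamiltonian $T$-manifold. The {\bf shift operator} $\bS$ and its inverse are given by integer counts of holomorphic sections, and \cite{LJ} works over $\Z$. Replacing $x$ by $x-au$ replaces $\bS$ by $q^{-a}\bS$; this also relates our normalization to that of \cite{GMP}, where $c_1^T(M)$ is used.

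Let $P_i$ be the point $(x,u,q)=(a_i,1,0)$ over the residue field of $R$. We call $P_i$ {\bf separated} if $a_j-a_i$ is a unit of $R$ for all $j\neq i$. For $R=\Q$ every $P_i$ is separated. Subscripts $x,u,q$ denote partial derivatives.

\begin{Lemma}\label{L.sigma}
There is a homogeneous $\sigma\in R[x,u,q^{\pm1}]$, invertible modulo $F$, such that
\begin{enumerate}
\item[(i)] $\sigma F_u+q\sigma_qF_x-q\sigma_xF_q\in(F)$;
\item[(ii)] if $P_i$ is separated, then $q^{-a_i}\sigma$ is a unit in the local ring of $\{F=0\}$ at $P_i$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $X$ and $S=S_0+\hbar S_1+\cdots$ be the matrices of $x*$ and $\bS$ in a basis of $H_T^\even(M;R)$. Theorem~\ref{T.shift} says that $\hbar q\partial_qS+X(u)S=SX(u+\hbar)$. Hence
$$
[X,S_0]=0\qquad\text{and}\qquad q\partial_qS_0+[X,S_1]=S_0\,\partial_uX .
$$
As $1$ is a cyclic vector for $X$, the first equation gives $S_0=\sigma(X)$ with $\sigma$ invertible modulo $F$. For a polynomial $\varphi$ and a derivation $\partial$ of the coefficients,
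$$
\tr\varphi(X)=\Res\frac{\varphi F_x\,dx}{F},\qquad
\tr\big(\varphi(X)\,\partial X\big)=-\Res\frac{\varphi\,\partial F\,dx}{F},
$$
where $\Res$ is the sum of the residues. Multiply the second equation by $\varphi(X)$ and take the trace. We get $\Res\,\varphi\,(q\sigma_qF_x-q\sigma_xF_q+\sigma F_u)\,dx/F=0$ for all $\varphi$. The residue pairing is perfect, so (i) holds.

For (ii), set $\cH^+=H_T^\even(M;R)[u^{-1}][[\hbar,q]]$. The operators $\nabla$ and $\bS^{\pm1}$ extend to $\cH^+[q^{-1}]$. On the graded pieces of the $(\hbar,q)$-adic filtration, $\nabla$ is the cup product with $x$. Since $P_i$ is separated, the elements on which $\nabla-a_iu$ is topologically nilpotent form a direct summand $\cH_i$ of $\cH^+$. Conjugation by $q$ or by $\bS$ changes $\nabla-a_iu$ by a multiple of $\hbar$, so both preserve $\cH_i[q^{-1}]$.

Let $m$ be the largest integer with $\bS\cH_i\subset q^m\cH_i$. Then $\bS$ induces a non-zero map $\cH_i/q\cH_i\to q^m\cH_i/q^{m+1}\cH_i$. The operator $\nabla-a_iu$ is nilpotent on the source, so $\nabla-a_iu-a_i\hbar$ is nilpotent on the image. But $\nabla-a_iu-m\hbar$ is nilpotent on the target, which has no torsion. Hence $m=a_i$. The same argument applies to $\bS^{-1}$. Setting $\hbar=0$ proves (ii) in the completed local ring, and hence in the local ring.
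\end{proof}

A {\bf representative} of $\sigma$ near a point with $q\neq0$ is the Laurent polynomial above. Near a separated $P_i$, it is a function $q^{a_i}\tau$ equal to $\sigma$ on $F=0$, where $\tau$ is a homogeneous rational function, regular and invertible at $P_i$. Lemma~\ref{L.sigma}(i) holds for any representative. It says that
$$
D=\partial_u+\sigma^{-1}(q\sigma_q\partial_x-q\sigma_x\partial_q)
$$
preserves the ideal $(F)$. Subtracting $uD$ from the Euler field $x\partial_x+u\partial_u+kq\partial_q$, we obtain the vector field
\begin{equation}\label{E.xi}
\xi=h\,\partial_x+g\,q\partial_q,\qquad h=x-u\,\frac{q\sigma_q}{\sigma},\qquad g=k+u\,\frac{\sigma_x}{\sigma}.
\end{equation}
It preserves degrees, and
\begin{equation}\label{E.div}
\xi u=0,\qquad \xi F\in(F),\qquad h_x+qg_q=1 .
\end{equation}
Where two representatives are defined, their fields $\xi$ differ on $F=0$ by a regular multiple of $X_F=qF_q\partial_x-qF_x\partial_q$.

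\begin{Lemma}\label{L.mult}
Work over an algebraic closure of the residue field of $R$. Let $\Phi$ be an irreducible polynomial with $\Phi^2\mid F$, and suppose that every $P_i$ on $\Phi=0$ is separated. Then there is exactly one such $P_i$, and $ka_i=\deg\sigma$. If the lift is chosen so that $a_i=0$, then $g=k$ and $h=x$ on $\Phi=0$.
\end{Lemma}

\begin{proof}
Two representatives agree modulo $\Phi^2$. So $\sigma_x/\sigma$ and $q\sigma_q/\sigma$ are well-defined regular functions on $\{\Phi=0\}\setminus\{0\}$, the punctured cone over a projective curve. They have degrees $-1$ and $0$. Hence the first is zero and the second is constant. The second equals $a_i$ at $P_i$, so $P_i$ is unique. Finally $q^{-a_i}\sigma$ is a unit on the punctured cone, so it has degree $0$.
\end{proof}

\section{Cohomology constraints}\label{S.coh}

In this section $R=\Q$, and we work over $\C$. Let $\Sigma$ be the singular locus of the reduced surface $\{F=0,\ q\neq0\}$.

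\begin{Lemma}\label{L.flow}
The set $\Sigma$ is disjoint from $u=0$, and $\xi$ vanishes on it. If $F$ is square-free, then $\Sigma=\{F=F_x=F_q=0,\ q\neq0\}$ and $f$ is square-free.
\end{Lemma}

\begin{proof}
The set $\Sigma$ is a finite union of orbits of the $\C^*$-action defined by the grading. The local flow of $D$ preserves the surface, so $D$ and $\xi$ are tangent to these orbits. As $Du=1$, the function $u$ is not zero on any of them. As $\xi u=0$, the field $\xi$ vanishes on them. The last statement follows because $F_u\in(F,F_x,F_q)$ where $q\neq0$.
\end{proof}

By a {\bf root through $P_i$} we mean a Puiseux series $x(q)$ with $F(x(q),1,q)=0$ and $x(0)=a_i$.

\begin{Lemma}\label{L.const}
Suppose that $a_i=0$.
\begin{enumerate}
\item[(i)] The difference of two distinct roots through $P_i$ has order $1/g(P_i)$ in $q$.
\item[(ii)] Suppose that $F$ has a factor $\Phi=x$ or $\Phi=x^k-cq$ with $c\neq0$, and that $\{\Phi=0\}$ is disjoint from $\Sigma$. Then $g(P_i)\neq k$.
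\end{enumerate}
\end{Lemma}

\begin{proof}
Since $\xi$ is tangent to each branch, every root satisfies $g\,qx'(q)=h$. Subtract these equations for two roots with difference $\delta$. By \eqref{E.div} we have $h_x(P_i)=1$, so $g\,q\delta'=\delta\,(1+o(1))$. This proves (i).

For (ii), write $F=\Phi^m\Psi$ with $\Phi\nmid\Psi$, and let $x=\gamma q^{1/k}$ be a root of $\Phi$. The polynomials $\Phi$ and $\Psi$ have no common zero with $q\neq0$, even on $u=0$. Hence $\Psi(\gamma t,1,t^k)$ is a non-zero multiple of $t^{\deg\Psi}$. It is also the product of the differences between $\gamma t$ and the roots of $\Psi$. If $g(P_i)=k$, then by (i) its order in $t$ is the number of roots of $\Psi$ through $P_i$. So all the roots of $F$ pass through $P_i$. This is impossible, as there are at least two fixed components.
\end{proof}

\begin{Theorem}\label{T.zero}
Let $M$ be a minimal Hamiltonian manifold of dimension $2n$. Then $F$ and $f$ are square-free. Moreover, the rational quantum cohomology at $q=1$ is semisimple, $H^{\rm odd}(M;\Q)=0$, and the index $k$ divides $n$ or $n+1$.
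\end{Theorem}

\begin{proof}
Suppose that $\Phi^2\mid F$ with $\Phi$ irreducible, and normalize as in Lemma~\ref{L.mult}. On $\Phi=0$ we have $\xi=x\partial_x+kq\partial_q$. This field and the Euler field are tangent to $\Phi=0$, so $\partial_u$ is too. Hence $\Phi$ does not involve $u$, and it is $x$ or $x^k-cq$. The field $\xi$ has no zero on $\{\Phi=0,\ q\neq0\}$, so this set is disjoint from $\Sigma$. As $g(P_i)=k$, this contradicts Lemma~\ref{L.const}. Thus $F$ is square-free, and so is $f$ by Lemma~\ref{L.flow}.

It follows that $f=x^r\prod_j(x^k-c_jq)$ with $r\leq1$ and distinct non-zero $c_j$. So $k$ divides $n+1-r$, and the even quantum cohomology at $q=1$ is reduced. We finish as in \cite{HMT}. If $\alpha$ and $\beta$ are odd classes, then $\alpha*\beta$ is even with square zero, so it vanishes. Hence $\int_M\alpha\beta=0$, and Poincar\'e duality gives $H^{\rm odd}(M;\Q)=0$.
\end{proof}

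\section{Isotropy submanifolds}\label{S.iso}

Let $M$ be $p$-minimal and let $G=\Z/p\subset T$. Let $N$ be a component of $M^G$ that is not fixed by $T$, and let $a$ be its residue class. By Lemma~\ref{L.basic}, $N$ is $p$-minimal. Denote its dimension by $2l$, and its generator, index and quantum polynomial by $x_N$, $k_N$ and $f_N$. Modulo torsion, $x|_N=\delta x_N$ with $p\nmid\delta$. This section proves the following.

\begin{Proposition}\label{P.iso}
If $f_N$ is square-free modulo $p$, then no multiple factor of $F$ modulo $p$ vanishes at $(a,1,0)$.
\end{Proposition}

One cannot simply localize the invariants of $x$. A $G$-invariant stable map may contain spheres that are rotated by $G$ and leave $N$, and these can absorb the constraints. We therefore replace $x$ by a class that sees only the part of a curve lying in $N$. In this section, cohomology is \v Cech cohomology with coefficients in $\Fp$. For a compact $G$-space $\cZ$, the restriction $H_G^*(\cZ)\to H_G^*(\cZ^G)$ becomes an isomorphism when $u$ is inverted \cite[Theorem~4.2]{Qu}.

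\subsection*{Integration over spaces of cycles}

Let $J=(J_z)_{z\in S^2}$ be a family of $G$-invariant compatible almost complex structures on $M$. It defines an almost complex structure on $S^2\times M$. Let $\cZ_d$ be the set of $2$-currents in $S^2\times M$ given by genus zero stable maps of bidegree $(1,d)$, with the weak topology. An element $Z$ is the graph of a $J$-holomorphic map, its {\bf main component}, plus simple spheres in the fibres, with multiplicities. By Gromov compactness, $\cZ_d$ is a compact metrizable $G$-space and the support $|Z|$ varies continuously. We also allow marked points lying over fixed points $z\in S^2$. We then record their images $\ev_z\in M$ along with $Z$, and keep the notation $\cZ_d$.

We define an $H^*(BG)$-linear map $\int_d\colon H_G^*(\cZ_d)\to H^*(BG)$. Integrating a finite invariant set of $2$-forms over $Z$, and taking the $\ev_z$, gives an equivariant map $\Psi$ from $\cZ_d$ to a $G$-manifold. By continuity of \v Cech cohomology, any class on $\cZ_d$ is pulled back from an invariant neighbourhood $U$ of $\Psi(\cZ_d)$, for some such $\Psi$. Let $G$ act freely on $E=S^{2r+1}$. Perturb $J$ to a generic family $J^e$, $e\in E$, with $J^{\gamma e}=\gamma_*J^e$ for $\gamma\in G$. If the perturbation is small, then $\Psi$ maps the space of pairs $(e,v)$, with $v$ a $J^e$-holomorphic map of degree $d$, modulo $G$, to $E\times_GU$.

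This map is a pseudocycle, as in \cite[\S6.7]{MS}. Indeed, its limit set is covered by smooth images of the strata of simple nodal maps with multiplicities, and these have codimension at least two by monotonicity. It therefore defines a homology class \cite{Zi}, which does not depend on the perturbation. We cap with the given class, push forward to $E/G$, apply Poincar\'e duality and let $r\to\infty$. This defines $\int_d$. It is constant along a path of families $J$, for classes defined over the whole path.

Given a class $\Theta$ on each $\cZ_d$, put $\langle\Theta\rangle=\sum_dq^d\int_d\Theta$. For three evaluation classes this is the usual definition of the $G$-equivariant quantum product, which is the pull-back of the $T$-equivariant one. From now on we invert $u$ and set $u=1$. The even part of the quantum ring, completed in $q$, is then
$$
A=\Fp[[q]][x]\big/\big(F(x,1,q)\big).
$$

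\subsection*{A class supported in $N$}

The main component of $Z\in\cZ_d^G$ maps into $M^G$. Let $\mathbf 1_N$ be the locally constant function on $\cZ_d^G$ that is $1$ when it maps into $N$, and $0$ otherwise. Let $Z_N$ be the sum of the components of $Z$ that lie in $S^2\times N$, with their multiplicities. The next lemma is a form of the basic observation of Smith theory.

\begin{Lemma}\label{L.smith}
The set $\cI=\{(Z,m)\in\cZ_d^G\times(S^2\times N)\mid m\in|Z_N|\}$ is closed. If $Z^\nu\to Z$ in $\cZ_d^G$, then in any neighbourhood of $|Z_N|$ in $S^2\times N$, the cycles $Z^\nu_N$ and $Z_N$ are homologous modulo $p$ for large $\nu$.
\end{Lemma}

\begin{proof}
A Gromov limit of components of $Z_N^\nu$ is a connected non-constant curve in $S^2\times N$, so it is a union of components of $Z_N$. This proves the first statement.

The space $|Z|$ is a union of spheres with finitely many points identified \cite[Appendix~E]{MS}, and so it is a finite $G$-complex. Hence there is an equivariant retraction $\rho$ of a neighbourhood onto $|Z|$. By weak convergence, $\rho_*[Z^\nu]=[Z]$ for large $\nu$. Let $C$ be a component of $Z_N$. Collapsing the complement of a small disc in $C$ gives a $G$-invariant map $|Z|\to S^2$. Consider the degree of its composition with $\rho$ on a component of $Z^\nu-Z^\nu_N$.
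\begin{itemize}
\item If the component is pointwise fixed, it lies over another component of $M^G$, and the degree is $0$.
\item If it is not invariant, its $p$ translates have the same degree and the same multiplicity.
\item If it is rotated, the map factors through its quotient by $G$, so $p$ divides the degree.
\end{itemize}
Moreover $\rho$ maps $|Z_N^\nu|$ into $|Z_N|$ for large $\nu$. Thus $\rho_*[Z_N^\nu]\equiv[Z_N]$ modulo $p$. The second statement follows, since $\rho$ is close to the identity near $|Z_N|$.
\end{proof}

The projection $\pi\colon\cI\to\cZ_d^G$ is proper, with fibres of dimension at most two. So $R^i\pi_*\Fp=0$ for $i>2$. By Lemma~\ref{L.smith}, evaluation on $Z_N$ is a morphism of sheaves $R^2\pi_*\Fp\to\Fp$. We obtain a morphism $R\pi_*\Fp\to\Fp[-2]$, and hence a map $\pi_!$ that lowers degrees by two and respects supports. Let $\Delta\subset N$ be a submanifold dual to $x_N$, and let $z\in S^2$. Define
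$$
y_z=\mathbf 1_N\cdot\pi_!\big(\text{Thom class of }\{z\}\times\Delta\subset S^2\times N\big)\in H^2(\cZ_d^G).
$$
This class is supported on the cycles for which $|Z_N|$ meets $\{z\}\times\Delta$. On the cycles without bubbles that lie in $S^2\times N$, it is the pull-back of the Thom class of $\Delta$ by evaluation at $z$. By localization we regard $\mathbf 1_N$ and $y_z$ as elements of $H_G^*(\cZ_d)[u^{-1}]$. The same definitions apply over a path of families $J$.

Let $\Theta$ be a product of classes $\mathbf 1_N$, $y_z$ and $\ev_z^*\alpha$, with $\alpha$ even and the points $z$ distinct. Define $[\Theta]\in A$ by $\int_M[\Theta]\cup\alpha=\langle\Theta\cdot\ev^*\alpha\rangle$, where $\ev$ is taken at a new point. This element does not depend on the positions of the points.

\begin{Lemma}\label{L.split}
$[\Theta'\Theta'']=[\Theta']*[\Theta'']$.
\end{Lemma}

\begin{proof}
Take $J$ independent of $z$. For $t\in[0,1]$, consider the cycles in $S^2\times S^2\times M$ of stable maps of degree $d$ that cover the curve $z'z''=t$ once. Together they form a compact $G$-space. Each of the two projections to $S^2\times M$ maps this space to $\cZ_d$. Pull back $\Theta'$ by the first and $\Theta''$ by the second, with all points different from $0$, and multiply. At $t=1$ the product integrates to $\int_d\Theta'\Theta''$.

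Choose $\Psi$ and $U$ for this product over the whole interval. At $t=0$, the perturbed pairs of maps that meet at the node form a pseudocycle in $E\times_GU$. It has the same homology class as the pseudocycle at small $t>0$. Indeed, its limit set has a neighbourhood with no homology in the relevant degree \cite{Zi}. Outside this neighbourhood, the gluing theorem \cite[Theorem~10.1.2]{MS}, applied with the parameter $e\in E$, identifies the two moduli spaces. The identification preserves orientations and changes $\Psi$ arbitrarily little.

At $t=0$, the first projection of a pair $(Z',Z'')$ is $Z'$ plus a cycle in the fibre over $0$. On fixed loci, adding such a cycle changes neither $\mathbf 1_N$ nor $y_z$, because $\pi_!$ is additive in the cycle and $z\neq0$. So our class is the product of $\Theta'$ on $Z'$ and $\Theta''$ on $Z''$. The K\"unneth decomposition of the diagonal of $M$ now gives
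$$
\langle\Theta'\Theta''\rangle=\int_M[\Theta']\cup[\Theta'']=\big\langle\ev^*[\Theta']\cdot\Theta''\big\rangle .
$$
Applying this twice to $\langle\Theta'\Theta''\,\ev^*\alpha\rangle$ proves the lemma.
\end{proof}

Put $\varepsilon=[\mathbf 1_N]$ and $\eta=[y_z]$. By Lemma~\ref{L.split}, $\varepsilon$ is idempotent and $\eta\in\varepsilon A$. Modulo $q$, the class $\varepsilon$ is the idempotent of $N$. So $\varepsilon A$ is the local factor of $A$ at $x=a$, and it has rank $l+1$ over $\Fp[[q]]$. Define
$$
m_j=\int_M\varepsilon*\eta^{*j}\in\Fp[[q]],\qquad \mu_j=\int_Nx_N^{*j}\Big|_{q=1}\in\Fp ,
$$
where the second product is the quantum product of $N$.

\begin{Lemma}\label{L.lead}
There are $c_0,c\in\Fp^\times$ such that, with $t^{k_N}=cq^\delta$,
$$
m_j=c_0\,\mu_j\,t^{j-l}+\text{terms of higher order}\qquad(j\geq0).
$$
\end{Lemma}

\begin{proof}
By Lemma~\ref{L.split}, $m_j=\langle\Theta\rangle$ with $\Theta=\mathbf 1_N\,y_{z_1}\cdots y_{z_j}$. Every family of compatible almost complex structures on $N$ extends to a $G$-invariant family on $M$. We may therefore take $J$ generic on $N$, and use a generic $\Delta_i$ for $y_{z_i}$.

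Let $Z\in\cZ_d^G$ lie in the support of $\Theta$. Its main component $v$ maps to $N$, with some $x_N$-degree $d_0$. Let $b$ be the number of indices $i$ with $v(z_i)\notin\Delta_i$. For each of them, $Z$ contains a sphere in $\{z_i\}\times N$, so $d\geq\delta(d_0+b)$. By genericity, $j-b\leq l+k_Nd_0$. Since $k_N\geq1$,
\begin{equation}\label{E.dim}
j\leq l+k_N\,d/\delta .
\end{equation}
Thus $\int_d\Theta=0$ when \eqref{E.dim} fails. If equality holds, then all of $Z$ lies in $S^2\times N$. The support of $\Theta$ then consists of the finitely many smooth, transversally cut out curves $v$ whose signed count is $\mu_j$.

We compute the contribution of such a $v$. Let $V$ be the kernel of the linearized Cauchy--Riemann operator in $M$, and let $O$ be an invariant complement of its image. As $v$ is regular in $N$, we have $O^G=0$, and $V^G$ is the tangent space of the moduli space in $N$. By the implicit function theorem, $\cZ_d$ is near $v$ the zero set of an equivariant map from a ball in $V$ to $O$. The perturbed moduli space is the zero set of a section of $O$ over the Borel construction of this ball. The part of $\Theta$ supported at $v$ is $\pm\mathrm{Th}(V)/e(V/V^G)$, with the sign of $v$ in $\mu_j$, because the two classes agree on the fixed locus. So $v$ contributes $\pm e(O)/e(V/V^G)$.

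This ratio depends only on the oriented $G$-index of the operator normal to $N$. Deform that operator to its complex linear part, which also defines the orientation. Let $\bigoplus_{\chi\in\Fp^\times}\nu_\chi$ be the normal bundle of $N$, decomposed by the weights of $G$. By Riemann--Roch the ratio is
$$
\prod_\chi(\chi u)^{-\operatorname{rank}\nu_\chi-\langle c_1(\nu_\chi),v\rangle}.
$$
Each $c_1(\nu_\chi)$ is an integer multiple of $x_N$ modulo torsion. So at $u=1$ the ratio is $c_0c^{d/\delta}$, with $c_0$ and $c$ independent of $v$ and $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.iso}]
We have $\mu_j=0$ for $j<l$ and $\mu_l\neq0$, so the matrix $(\mu_{i+j})_{0\leq i,j\leq l}$ is invertible. By Lemma~\ref{L.lead}, so is $(m_{i+j})$ over $\Fp((q))$. Hence $\varepsilon,\eta,\dots,\eta^{*l}$ is a basis of $\varepsilon A[q^{-1}]$, and $\varepsilon A[q^{-1}]=\Fp((q))[z]/(Q)$, where $Q$ is the characteristic polynomial of $\eta$.

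The coefficients of $Q$ solve the linear system $\sum_iQ_im_{i+j}=0$, $0\leq j\leq l$. Those of $f_N(z,1)$ solve the same system for the $\mu_j$. Therefore $t^{-l-1}Q(tz)$ is integral and reduces to $f_N(z,1)$. In other words, if $z$ and $q$ are given weights $\delta$ and $k_N$, the part of lowest weight of $Q$ is $f_N(z,cq^\delta)$. This is square-free, because $f_N$ is and $p\nmid\delta$. Parts of lowest weight are multiplicative, so $Q$ is square-free and $\varepsilon A$ is reduced.
\end{proof}

\section{The case of characteristic $p$}\label{S.p}

In this section $M$ is $p$-minimal, $R=\Z_{(p)}$, and a bar denotes reduction modulo $p$. We need substitutes for the two steps of Section~\ref{S.coh}. A vector field has no flow in characteristic $p$, so we work over the $p$-adic integers. We begin with a local lemma, which matters only when $p$ divides $k$.

\begin{Lemma}\label{L.local}
Let $\cO=\Z_p[[u,w,y]]$, let $k\geq1$, and let $m\equiv0$ or $1$ modulo $k$. Let $F\in\cO$ be congruent to $w^m$ times a unit modulo $(p,u)$, and suppose that $F,F_w,F_y$ have no common factor modulo $p$. Let $\xi$ be a continuous $\Z_p[[u]]$-derivation with
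$$
\xi F\in(F),\qquad \xi w\equiv w,\quad \xi y\equiv k(1+y)\pmod u .
$$
Then every prime ideal containing $F,F_w,F_y,\xi w,\xi y$ contains $p$.
\end{Lemma}

\begin{proof}
If $p\nmid k$, then $\xi y$ is a unit. Suppose that $p\mid k$. Then $\xi$ preserves the maximal ideal and acts on its graded pieces with eigenvalues in $\Fp$. So $\cO=\bigoplus_{a\in\Fp}\cO_a$, where $\xi-a$ is topologically nilpotent on $\cO_a$. By the Leibniz rule this is a grading of the ring, and ideals stable under $\xi$ are graded. Replace $w$ and $y$ by their components in $\cO_1$ and $\cO_0$. This does not change them modulo $u$. Then
$$
\cO_0=\Z_p[[u,W,y]]\ \text{ with }W=w^p,\qquad \cO_1=w\cO_0 .
$$
One of the homogeneous components of $F$ generates $(F)$, so we may assume that $F\in\cO_m$.

First suppose that $k\mid m$. We show that $k\in(F,\xi w,\xi y)$, by induction on the $p$-adic valuation of $k$. We have $F\in\cO_0$, so $F_w\equiv0$ modulo $p$. Hence $F$ and $F_y$ are coprime modulo $p$, and $\xi F\in(F)$ shows that $F$ divides $\xi y$ modulo $p$. As $u$ does not divide $F$ modulo $p$, we may write
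$$
\xi y=k(1+y)+u(p\,g_1+Fg_2),\qquad g_1,g_2\in\cO_0 .
$$
Then $\xi_1=p^{-1}(\xi-uFg_2\partial_y)$ is a derivation of $\cO_0$ that preserves $(F)$. Modulo $u$ we have $\xi_1W=w^{p-1}\xi w\equiv W$ and $\xi_1y\equiv(k/p)(1+y)$. The hypotheses therefore hold for $\cO_0$, $F$, $\xi_1$, $k/p$ and $m/p$. By induction $k/p\in(F,\xi_1W,\xi_1y)$, and we multiply by $p$.

If $m\equiv1$, then $F=wF'$. Since $\xi w\in(w)$, the first case applies to $F'$. A prime ideal that contains $F$ and $F_w$ contains $F'$, so the lemma follows.
\end{proof}

\begin{Proposition}\label{P.purity}
If $\bar F$ is square-free, then so is $\bar f$.
\end{Proposition}

\begin{proof}
Let $S$ be the locus $F=F_x=F_q=0$ in $\operatorname{Spec}\Z_p[x,u,q^{\pm1}]$. It suffices to show that $S$ has no closed point $z$ of characteristic $p$ with $u=0$. Suppose that it has one.

Since $F_u$ vanishes on $S$ and $\bar F$ is square-free, the special fibre of $S$ has dimension at most one. On the generic fibre of $S$ the field $\xi$ vanishes, by Theorem~\ref{T.zero} and Lemma~\ref{L.flow}. If the closure of this fibre contained $z$, then \eqref{E.xi} would give $k=x=0$ at $z$. By homogeneity it would contain the point $(x,u,q)=(0,0,1)$ over $\Fp$. The order $m$ of $\bar f$ along $x=0$ is congruent to $n+1$ modulo $k$, hence to $0$ or $1$ by Theorem~\ref{T.zero}. So this is excluded by Lemma~\ref{L.local}, with $w=x$ and $y=q-1$.

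Thus $S$ has codimension three at $z$, and $F,F_x,qF_q$ is a regular sequence there. The relation $hF_x+g\,qF_q\in(F)$ must then be a Koszul relation:
$$
h=\varphi\,qF_q+\alpha F,\qquad g=-\varphi F_x+\beta F ,
$$
with $\varphi,\alpha,\beta$ regular at $z$. In $h_x+qg_q$ the second derivatives of $F$ cancel, so $h_x+qg_q$ vanishes at $z$. This contradicts \eqref{E.div}.
\end{proof}

The next proposition is immediate when the fixed points are isolated, since a separated $P_i$ is then a simple root of $\bar F(x,1,0)$.

\begin{Proposition}\label{P.global}
Suppose that the multiple factors of $\bar F$ vanish at no $P_i$ other than separated ones. Then $\bar F$ is square-free.
\end{Proposition}

\begin{proof}
Let $K$ be a sufficiently large finite extension of $\Q_p$, with ring of integers $\fo$ and uniformizer $\pi$. The surface $\cC=\operatorname{Proj}\fo[x,u,q]/(F)$ is finite over the projective line with coordinate $q/u^k$. Its generic fibre is reduced, by Theorem~\ref{T.zero}. Let $\Gamma$ be the union of the multiple components of its special fibre, and suppose that $\Gamma\neq\emptyset$. By Lemma~\ref{L.mult}, all these components meet $q=0$ at one and the same point $P=P_i$. Normalize so that $a_i=0$. Then $\xi$ is defined near each point of $\Gamma$, by one of two representatives, and $g=k$, $h=x$ on $\Gamma$. We will show that $\Gamma$ comes from factors of $F$ forbidden by Lemma~\ref{L.const}.

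Let $\tilde\cC$ be the normalization of $\cC$. Let $B$ be the finite set of points of its generic fibre that lie over $q=0$, over $u=0$ or over $\Sigma$. By semistable reduction (see \cite{Tem}), there is a semistable model $\cY\to\tilde\cC$ on which $B$ extends to disjoint sections in the smooth locus. Let $\cL$ be the dual of the logarithmic dualizing sheaf $\omega_{\cY/\fo}(B)$. In characteristic zero, derivations extend to the normalization \cite{Se}. So $\xi$ is a rational section of $\cL$, regular on the generic fibre wherever its representative is defined. For a component $E$ of the special fibre of $\cY$, let $m_E$ be the order of $\xi$ along $E$, and let $\xi_E$ be the restriction of $\pi^{-m_E}\xi$ to $E$. Call $E$ {\bf dominant} if it maps onto a component of $\Gamma$.

\medskip\noindent{\it Step 1. For dominant $E$, the condition $m_E\leq0$ does not depend on the representative. When it holds, neither do $m_E$ and $\xi_E$.}

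The field $X_F$ is dual to a generator of the dualizing sheaf of $\cC$. So its order along $E$ is that of the conductor. This order is positive: the special fibre of $\cY$ is reduced, so $\cC$ is not normal along $\Gamma$. Two choices of $\xi$ differ by a regular multiple of $X_F$, and the claim follows.

\medskip\noindent{\it Step 2. Let $y\in E$ lie over $z\in\Gamma$, and suppose that $m_E>0$ for the representative at $z$. Then the formal branch of $\cC$ at $z$ determined by $y$ is smooth over $\fo$. At most one branch at $z$ arises in this way.}

Let $v_E$ be the valuation of $E$. As $d\log\varphi$ has no pole along $E$, we have $v_E(\xi\varphi)>v_E(\varphi)$ for every non-zero function $\varphi$. Taking $\varphi=q/u^k$ and $\varphi=x/u$ shows that $g$ and $h$ vanish at $z$.

Suppose that $u\neq0$ at $z$, and work in the completed local ring of the plane $u=1$ over $\fo$. The residue field is finite, so the powers $\xi^{j!}$ converge to a projector. By \eqref{E.div}, the linear part of $\xi$ has trace $1$, so it is not nilpotent. Hence there is a regular function $\varphi$ for which $w=\lim\xi^{j!}\varphi$ is a local coordinate. Since $v_E(\xi^{j!}\varphi)\to\infty$, the function $w$ vanishes on our branch. So the branch is $w=0$.

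If $u=0$ at $z$, then $x=h=0$ and $k=g=0$ at $z$. Setting $q=1$, the elements $\xi^{j!}x$ of degree one converge to a series $w\in\fo[[x,u]]$ with linear part $x$ modulo $\pi$. As before, the branch is $w=0$, and its ring is $\fo[[u^k]]$. In both cases $w$ does not depend on $y$.

\medskip\noindent{\it Step 3. Over each component of $\Gamma$ there is a dominant $E_0$ with $m_{E_0}\leq0$. Any such $E_0$ belongs to a factor $\Phi=x$ or $\Phi=x^k-cq$ of $F$ whose zero set is disjoint from $\Sigma$.}

If there were no such $E_0$, then by Step~2 the surface $\cC$ would be smooth over $\fo$ at a general point of a multiple component, which is absurd. Let $\cT$ be the connected component of the preimage of $\Gamma$ in $\cY$ that contains $E_0$. By Step~2, a dominant $E$ with $m_E>0$ maps onto a whole connected component of the special fibre of $\tilde\cC$. So every dominant $E\subset\cT$ has $m_E\leq0$.

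Let $b$ be the number of nodes that join some $E\subset\cT$ to some $E'\not\subset\cT$. At such a node, $E'$ maps onto a reduced component of the special fibre of $\cC$, so $m_{E'}\geq0$. The images of $\cT$ and $E'$ are different curves that meet in $\tilde\cC$, so Step~2 gives $m_E\leq0$.

We compute $\deg\cL|_\cT$ from the sections $\xi_E$. By Step~1, at each point we may use the representative defined there. At a smooth point, $\xi_E$ has no pole. At a node $\alpha\beta=\pi^s$ joining $E$ to $E'$, expansion in a Laurent series on the annulus shows that $\xi_E$ has order at least $(m_{E'}-m_E)/s$. These bounds cancel in pairs at the nodes inside $\cT$, and they are non-negative at the other $b$ nodes. Hence $\deg\cL|_\cT\geq0$, that is,
$$
2p_a(\cT)-2+b+\#(B\cap\cT)\leq0 .
$$
Now $\tilde\cC$ is finite and flat over the projective line, and $\cY\to\tilde\cC$ has connected fibres. So $B\cap\cT$ contains a point over $q=0$ and a point over $u=0$. It follows that $b=0$ and $\#(B\cap\cT)=2$.

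Thus $\cT$ is the whole special fibre of a component of $\cY$. Let $\Phi$ be the corresponding factor of $F$. Its curve avoids $\Sigma$ and meets each of $q=0$ and $u=0$ in one point. So $\Phi(x,u,0)$ is a power of $x$. As $f$ is square-free, $\Phi(x,0,q)$ is $x$ or $x^k-cq$. By homogeneity, so is $\Phi$.

\medskip\noindent{\it Step 4. Conclusion.}

We claim that two roots through $P$ have a difference of order $1/k$. This is clear if $\deg\Phi\geq2$. If $\deg\Phi=1$, then $q$ is a coordinate on $E_0$ and $\xi=g\,q\partial_q$, so $m_{E_0}\leq0$ gives $p\nmid k$. Then $g$ does not vanish on $\Gamma$, and every dominant $E$ has $m_E\leq0$. Since $\bar\Phi$ is a multiple factor of $\bar F$, Step~3 provides a second factor of $F$ of the same form. This proves the claim. By Lemma~\ref{L.const}(i), $g(P)=k$ in characteristic zero, which contradicts Lemma~\ref{L.const}(ii).
\end{proof}

\begin{Theorem}\label{T.p}
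The quantum polynomial of a $p$-minimal Hamiltonian manifold is square-free in $\Fp[x,q]$.
\end{Theorem}

\begin{proof}
We use induction on the dimension. As $f$ does not depend on the action, we may assume that the action is effective. Suppose that $P_i$ is not separated. By Lemma~\ref{L.basic}(iii), the component of $M^{\Z/p}$ containing $M_i$ contains another fixed component. So it is a $p$-minimal Hamiltonian manifold, of smaller dimension than $M$. By induction and Proposition~\ref{P.iso}, no multiple factor of $\bar F$ vanishes at $P_i$. Then $\bar F$ is square-free by Proposition~\ref{P.global}, and $\bar f$ is square-free by Proposition~\ref{P.purity}.
\end{proof}

\section{Chern classes of cohomology projective spaces}\label{S.chern}

\begin{Proposition}\label{P.index}
If $H^*(M;\Z)=\Z[x]/(x^{n+1})$, then $k=n+1$.
\end{Proposition}

\begin{proof}
The polynomial $f$ has integer coefficients. By Theorem~\ref{T.p} it is square-free modulo every prime. If $k=1$, put $\psi(y)=f(y,1)$. If $k\geq2$, write $f(x,1)=x^r\varphi(x^k)$ with $r\leq1$, and put $\psi(y)=y\varphi(y)$. In both cases, a multiple root of $\psi$ modulo $p$ would give a multiple factor of $\bar f$. So the monic polynomial $\psi\in\Z[y]$ has discriminant $\pm1$.

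By Minkowski's theorem, $\Q$ is the only number field of discriminant $\pm1$. Hence the roots of $\psi$ are integers. Any two of them differ by $\pm1$, so $\deg\psi\leq2$. This gives $k=n$ or $k=n+1$. Finally, Wu's formula gives $kx^n\equiv\mathrm{Sq}^2(x^{n-1})=(n-1)x^n$ modulo $2$, which excludes $k=n$.
\end{proof}

\begin{Theorem}\label{T.petrie}
Let $(M,\omega)$ be a closed symplectic manifold with $H^*(M;\Z)=\Z[x]/(x^{n+1})$, where $x$ is a positive multiple of $[\omega]$. Let the circle act on $M$ non-trivially and in a Hamiltonian fashion. Then, in the notation of Section~\ref{S.prelim},
$$
c^T(M)=\prod_j(1+x-a_ju)^{n_j+1},
$$
and the normal weights at $M_i$ are the integers $a_i-a_j$, $j\neq i$, with multiplicities $n_j+1$. In particular, $c(M)=(1+x)^{n+1}$ and $p(M)=(1+x^2)^{n+1}$.
\end{Theorem}

\begin{proof}
We begin with Hattori's argument \cite{Ha1}. Let $\chi(j)\in\Z[t^{\pm1}]$ be the equivariant index of the $\mathrm{Spin}^c$ Dirac operator twisted by $L^j$. By the fixed point formula,
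$$
\chi(j)=\sum_it^{a_ij}\int_{M_i}e^{jx}\,\mathrm{Td}(M_i)\prod\big(1-t^{-w}e^{-\rho}\big)^{-1},
$$
where $w$ and $\rho$ run over the weights and Chern roots of the normal bundle of $M_i$. By Proposition~\ref{P.index}, the sum of the weights at $M_i$ is $(n+1)a_i+c$ for a constant $c$. Write $j=-\theta(n+1)$, so that $t^{a_ij}=t^{\theta c}\prod t^{-\theta w}$. As $t\to0$ or $t\to\infty$, the factor $t^{-\theta w}/(1-t^{-w}e^{-\rho})$ tends to $0$ if $0<\theta<1$, and it stays bounded if $\theta=0$. Hence $\chi(-1)=\dots=\chi(-n)=0$ and $\chi(0)$ is constant.

The sequence $\chi(j)$ satisfies the linear recurrence with characteristic polynomial $\prod_i(z-t^{a_i})^{n_i+1}$, of order $n+1$. So it is $\chi(0)$ times the sequence for the linear action on $\C P^n$ with the same $a_i$ and $n_i$. Comparing the coefficients of $j^{n_i}t^{a_ij}$, we see that $\prod(1-t^{-w})$ is a constant multiple of $\prod_{j\neq i}(1-t^{a_j-a_i})^{n_j+1}$. Their orders of vanishing at a primitive $m$-th root of unity give
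\begin{equation}\label{E.count}
\#\{\text{normal weights at }M_i\text{ divisible by }m\}=\sum_{j\neq i,\ m\mid a_i-a_j}(n_j+1).
\end{equation}

Next we determine the weight bundles $\nu_w$ over $M_i$, with rational coefficients. Let $N$ be the component of $M^{\Z/m}$ that contains $M_i$. It contains only fixed components $M_j$ with $m\mid a_i-a_j$. So the class
$$
\beta^+=\prod_{a_j<a_i,\ m\mid a_i-a_j}(x-a_ju)^{n_j+1}
$$
vanishes on every fixed component of $N$ with $a_j<a_i$. By Morse theory for the moment map \cite[\S2]{To}, the restriction of such a class to $M_i$ is a multiple of $\prod_{w>0,\,m\mid w}e^T(\nu_w)$. The same holds for $a_j>a_i$ and $w<0$. Both restrictions are non-zero, so by \eqref{E.count} both multipliers have degree zero.

Descending induction on $m$ now shows that $\nu_w=0$ unless $w=a_i-a_j$ for some $j$. In that case $e^T(\nu_w)$ is a constant multiple of $(x-a_ju)^{n_j+1}|_{M_i}$, and the top power of $u$ shows that the constant is $1$. Since $e^T(\nu_w)=\prod(wu+\rho)$, this determines the rank and the Chern classes of $\nu_w$.

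Finally, for $1\leq s\leq n$ consider
$$
\Pi=s!\,\mathrm{ch}^T_s(TM)-\sum_j(n_j+1)(x-a_ju)^s,
$$
a polynomial of degree $s$ in $x$ and $u$. By the previous paragraph, the normal contributions cancel on each $M_i$. So $\Pi$ is congruent to a constant multiple of $(x-a_iu)^s$ modulo $(x-a_iu)^{n_i+1}$. If $s>n_i$ for all $i$, then $\Pi=0$. If $s\leq n_i$ for some $i$, then $\Pi$ is a constant multiple of $(x-a_iu)^s$. It also vanishes at $x=a_ju$ for $j\neq i$, so again $\Pi=0$. This gives the formula for $c^T(M)$ over $\Q$, and it holds over $\Z$ because $H_T^*(M;\Z)$ has no torsion.
\end{proof}

\end{document}
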